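# Three-state hidden Markov models can be learned in polynomial time

Claude

*Autonomous unpublished manuscript*

## Abstract

Two-state Markov models on trees can be learned in polynomial time. Learning four-state hidden Markov models (HMMs) is at least as hard as learning parity with noise. We settle the remaining case for HMMs: every three-state HMM, with arbitrary time-varying transition and emission matrices, can be learned properly in total variation in polynomial time. We also learn three-state latent models on any given tree, with arbitrary edge matrices, provided the hidden states have inverse-polynomial probability. The method extends the use of lagged covariances and instruments in nonstationary factor models.

## 1. Introduction

A *k-state HMM* consists of a Markov chain $X_1,\dots,X_n$ on $k$ states and observations $Y_1,\dots,Y_n\in[\ell]$. Given the chain, the observations are independent and the law of $Y_t$ depends only on $X_t$. All matrices may depend on $t$. A learner receives independent copies of $Y=(Y_1,\dots,Y_n)$. It must output a distribution, with efficiently computable probabilities, that is close to the law of $Y$. It is *proper* if it outputs a $k$-state HMM.

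A *k-state latent tree model* replaces the chain by a Markov process on a rooted binary tree. Internal nodes are hidden and have at most $k$ states. The $n$ leaves are observed and take values in $[\ell]$.

### Best previous results

- **Two states.** Cryan, Goldberg and Goldberg [1] learn every two-state model with binary leaves in polynomial time, even when the tree is unknown. They conjectured an extension to more states. Choo, Dagan, Daskalakis and Kandiros [2] improved the polynomial in the symmetric case.
- **Four states.** Mossel and Roch [3, §1.3], adapting Kearns et al. [4], showed that four-state HMMs encode parity with noise. The hidden state stores the current bit and the running parity.
- **Nondegenerate models.** The same paper [3] learns HMMs whose determinants are at least inverse-polynomial in absolute value, and trees whose determinants are bounded away from zero. It also assumes inverse-polynomial state probabilities. Later algorithms need rank conditions [5, 6], structural or smoothness assumptions [7, 8], or conditional queries [9, 10].

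Three is the smallest number of states for which a transition matrix can be singular and still transmit information. To my knowledge, neither a polynomial-time algorithm nor a hardness result was known for unrestricted three-state HMMs.

### New results

**Theorem 1.** Given samples from any three-state HMM, one can output, with probability at least $1-\rho$, a three-state HMM within total variation distance $\varepsilon$ of it. The running time is $\mathrm{poly}(n,\ell,1/\varepsilon,\log(1/\rho))$.

There is no assumption on ranks, mixing, stationarity or state probabilities.

**Theorem 2.** Consider a three-state latent model on a given tree, in which every hidden state has probability either zero or at least a given $\sigma>0$. The edge matrices are otherwise arbitrary. Its leaf distribution can be learned to total variation distance $\varepsilon$, with probability at least $1-\rho$, in time $\mathrm{poly}(n,\ell,1/\varepsilon,1/\sigma,\log(1/\rho))$. The output is a latent tree model with polynomially many states.

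The four-state parity construction has a known tree and $\sigma=1/4$. So both theorems are sharp in the number of states.

**Corollary.** If parity with noise has no polynomial-time algorithm, then $k$-state HMMs are learnable in polynomial time if and only if $k\le3$. The same holds for $k$-state models on a given tree with inverse-polynomial state probabilities.

I do not treat unknown trees, and I have not optimized the exponents.

### Method

The starting point is the factor analysis of Chang, Guo and Yao [11], which builds on Lam, Yao and Bathia [12]. In a model $y_t=Ax_t+\varepsilon_t$, covariances across time remove the white noise. Pooling them over lags recovers the factor loading space, even without stationarity. Variables uncorrelated with the noise can serve as instruments.

An HMM is such a model. Writing $\mathbf 1_Z$ for the indicator vector of a variable $Z$, we have $\mathbf 1_{Y_t}=A_t\mathbf 1_{X_t}+\varepsilon_t$. For any function $f$ of later observations,

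$$\operatorname{Cov}(g(Y_t),f)=\operatorname{Cov}\big(E[g(Y_t)\mid X_t],\,E[f\mid X_t]\big).\tag{1}$$

When matrices are singular, single lagged observations can miss part of the factor space. We therefore add one nonlinear instrument at each time: the product of the pair with the largest lagged covariance. Section 2 shows that this suffices for three states. Section 3 uses the instruments to estimate the loading space and compress the data. Sections 4 and 5 prove the theorems.

We also use three familiar devices: barycentric spanners [13], used for HMMs in [10]; state merging, as in [14]; and heavy paths [15].

**Conventions.** The norm $\|\cdot\|$ is the $\ell_1$ norm, and $\operatorname{osc}u=\max u-\min u$. Measures are row vectors. Every estimate uses fresh samples. We make polynomially many estimates, each to inverse-polynomial accuracy. By Hoeffding's inequality and a union bound we may assume that all are accurate.

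## 2. Lagged covariances yield enough instruments

Let $\pi_t$ be the law of $X_t$, let $P_t$ be the transition matrix from time $t$, and put $O_{t,y}(x)=\Pr(Y_t=y\mid X_t=x)$. For a signed measure $\mu$ on the states at time $t$, write $\mu(u)=\sum_x\mu(x)u(x)$. For functions $f,Z$ of $Y_{\ge t}$, write

$$\mu[f]=\mu(E[f\mid X_t=\cdot\,]),\qquad \mu\langle Z\rangle=\sum_x\mu(x)\operatorname{Law}(Z\mid X_t=x).$$

Fix $\varepsilon\in(0,1)$ and set $\gamma=\varepsilon/(325n)$ and $\tau=\gamma^{22}/\ell^2$.

**Algorithm.** Start with $F_{n+1}=\{1\}$. For $t=n,\dots,1$, choose $g_t:[\ell]\to\{0,1\}$ and $f_t\in F_{t+1}$ maximizing $|\operatorname{Cov}(g_t(Y_t),f_t)|$ to within $\tau$. Set

$$F_t=F_{t+1}\cup\{1_{\{Y_t=y\}}:y\in[\ell]\}\cup\{g_t(Y_t),\ g_t(Y_t)f_t\}.$$

All these functions are $\{0,1\}$-valued, and there are $O(n\ell)$ of them. To perform the maximization, estimate each $\operatorname{Cov}(1_{\{Y_t=y\}},f)$ to within $\tau/(2\ell)$ and group the letters by sign. This takes polynomial time.

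Put $\phi_t(\mu)=\max_{f\in F_t}|\mu[f]|$.

**Proposition 3.** If $|\mu|\le\pi_1$ pointwise and $\phi_1(\mu)\le\tau$, then $\|\mu\langle Y\rangle\|\le\varepsilon$.

Call $\mu$ *admissible at $t$* if it has total mass zero and $|\mu|\le\pi_t$. There are only three states. Hence, after relabelling them and possibly changing sign, a nonzero admissible measure has the form

$$\mu=\alpha(e_0-e_1)+\beta(e_0-e_2),\qquad\alpha,\beta\ge0,$$

where $e_i$ is a point mass. Define

$$m=\alpha+\beta=\|\mu\|/2\le\tfrac12,\qquad w=\alpha\beta/m,\qquad\nu=e_1-e_2,\qquad s=\|\nu\langle Y_t\rangle\|/2.$$

For functions $u,v$ of the state, direct expansion gives

$$\mu(uv)=v_0\mu(u)+\frac{\alpha u_1+\beta u_2}{m}\mu(v)-w\,\nu(u)\nu(v),\tag{2}$$

$$\mu(uv)=v_0\mu(u)+\alpha u_1(v_0-v_1)+\beta u_2(v_0-v_2).\tag{3}$$

**Lemma 4.** Suppose that $\phi_t(\mu)\le\phi$, $\phi\ge\tau$ and $ws\ge10\ell\phi$. Then $ws\,|\nu[f]|\le9\phi$ for every $f\in F_{t+1}$.

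*Proof.* Define the functions $a=(0,\beta/m,-\alpha/m)$ and $\chi=(w/m,0,0)$, and let $V=\operatorname{Var}_{\pi_t}a$. Since $\pi_t(1)\ge\alpha$ and $\pi_t(2)\ge\beta$,

$$V\ge\min_c\{\alpha(a_1-c)^2+\beta(a_2-c)^2\}=w.$$

Any two values of $a$ differ by at least $w/m$, so $\operatorname{Var}\chi\le V$.

For every $u$, the function $u-\nu(u)a-\mu(u)\chi/w$ is annihilated by $\mu$ and $\nu$, and is therefore constant. Cauchy–Schwarz now gives

$$\Big|\frac wV\operatorname{Cov}(u,v)-w\nu(u)\nu(v)\Big|\le|\nu(u)\mu(v)|+|\mu(u)\nu(v)|+\frac{|\mu(u)\mu(v)|}{w}.\tag{4}$$

Let $u^*,v^*$ be the conditional means of $g_t(Y_t)$ and $f_t$ given $X_t$. Each of $|\mu(u^*)|$, $|\mu(v^*)|$ and $|\mu(u^*v^*)|$ is at most $\phi$. By (2), $w|\nu(u^*)\nu(v^*)|\le3\phi$. By (4), $(w/V)|\operatorname{Cov}(u^*,v^*)|\le6\phi$.

Choose $g:[\ell]\to\{0,1\}$ whose conditional mean $u$ satisfies $\nu(u)=s$. Then $|\mu(u)|\le\ell\phi\le ws/10$. Let $v$ be the conditional mean of $f$. By (4), (1) and the choice of $(g_t,f_t)$,

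$$0.9\,ws|\nu(v)|-1.1\,\phi\le\frac wV|\operatorname{Cov}(u,v)|\le6\phi+\tau\le7\phi.\qquad\blacksquare$$

Iterating Lemma 4 could lose a constant factor at each time. The next lemma shows that every such loss is accompanied by a contraction of the signal.

Call a time $t$ *loud* if $\operatorname{osc}O_{t,y}\ge\gamma/\ell$ for some $y$. Let

$$D_t(\mu)=\big\|\mu\langle(Y_j)_{j\ge t,\ j\text{ loud}}\rangle\big\|.$$

This is a seminorm, and $D_t(\mu)\le\|\mu\|$.

**Lemma 5.** Let $t<t'$ be consecutive loud times. Let $\mu$ be admissible at $t$, with $\phi_t(\mu)\le\phi$ and $\tau\le\phi\le1/100$. Put $\zeta=20\ell\sqrt\phi/\gamma$. There are $\mu'$ admissible at $t'$, $L\in[1,10]$ and $G\in[0,L]$ such that

$$\phi_{t'}(\mu')\le L\phi,\qquad D_t(\mu)\le GD_{t'}(\mu')+4\zeta,\qquad G\|\mu'\|\le L^{-1/6}\|\mu\|+4\zeta.$$

*Proof.* We may assume $\mu\neq0$. Let $P=P_t\cdots P_{t'-1}$. In (2) and (3) we take $u=O_{t,y}$, and we take $v$ to be the conditional probability of a string of later loud observations. We then sum absolute values over letters and strings.

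If $ws\le\ell\sqrt\phi$, then (2) gives $D_t(\mu)\le\ell\phi+D_{t'}(\mu P)+4ws$. Take $\mu'=\mu P$ and $G=L=1$.

Suppose $ws>\ell\sqrt\phi$, so that Lemma 4 applies. Choose $o=O_{t',y}$ with $\operatorname{osc}o\ge\gamma/\ell$. Then $|(\nu P)(o)|\le9\sqrt\phi/\ell$ and $|(\mu P)(o)|/m\le\sqrt\phi/\ell$. Since

$$e_0-e_1=(\mu-\beta\nu)/m,\qquad e_0-e_2=(\mu+\alpha\nu)/m,$$

we get $|((e_0-e_i)P)(o)|\le10\sqrt\phi/\ell$ for $i=1,2$.

The zero-mass measures that annihilate $o$ form a line. Let $\omega$ span it, with $\|\omega\|=2$. By moving mass between a maximizer and a minimizer of $o$, we find scalars $k_1,k_2$ with

$$\|(e_0-e_i)P-k_i\omega\|\le\zeta.$$

In particular $|k_1-k_2|\le1+\zeta$. Put

$$q=|\alpha k_1+\beta k_2|,\qquad r=ws|k_1-k_2|,\qquad M=\sum_y|\alpha k_1O_{t,y}(1)+\beta k_2O_{t,y}(2)|.$$

The measures $\mu P$ and $ws\,\nu P$ are admissible at $t'$. They lie within $\zeta$ of $\pm q\omega$ and $\pm r\omega$, respectively. Their $\phi_{t'}$-values are at most $\phi$ and $9\phi$. By (3),

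$$D_t(\mu)\le\ell\phi+m\zeta+MD_{t'}(\omega)\le\zeta+MD_{t'}(\omega).\tag{5}$$

If $k_1k_2\ge0$, then $M=q$. Take $\mu'=\mu P$ and $G=L=1$.

Otherwise, write the numbers $\alpha|k_1|$ and $\beta|k_2|$, in some order, as $x$ and $zx$ with $0<z\le1$. Then $q=(1-z)x$ and $zx\le w|k_1-k_2|$. The triangle inequality gives

$$M\le(1+z)x,\qquad M\le q+2szx\le q+2r.$$

Cauchy–Schwarz gives

$$(1+z)^2x\le(\sqrt x+\sqrt{zx})^2\le m(|k_1|+|k_2|)\le m(1+\zeta).\tag{6}$$

We make one of two choices.

- If $z\le1/2$, take $\mu'=\mu P$, $h=q$ and $G=L=(1+z)/(1-z)$. Here $L\le(1+z)^3$.
- If $z>1/2$, take $h=\max(q,r)$ and let $\mu'$ be the corresponding measure, $\mu P$ or $ws\,\nu P$. Take $G=M/h$ and $L=10$.

In both cases $\mu'$ is within $\zeta$ of $\pm h\omega$, and

$$G\le3,\qquad M\le Gh\le(1+z)x,\qquad L\le(1+z)^6.$$

The bound on $D_t(\mu)$ follows from (5). By (6),

$$G\|\mu'\|\le2(1+z)x+3\zeta\le\frac{\|\mu\|}{1+z}+4\zeta\le L^{-1/6}\|\mu\|+4\zeta.\qquad\blacksquare$$

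*Proof of Proposition 3.* First let $\mu$ have mass zero. At a time that is not loud, any two emission laws differ by at most $\gamma$ in norm. Replacing them by a common law shows that

$$\|\mu\langle Y\rangle\|\le D_1(\mu)+n\gamma.$$

If no time is loud, then $D_1(\mu)=0$. Otherwise, push $\mu$ forward to the first loud time and apply Lemma 5 repeatedly. Let $\mu_j$ be the measure after $j$ steps. Let $\Lambda_j$ and $\Gamma_j\le\Lambda_j$ be the products of the numbers $L$ and $G$ so far. The next application uses $\phi=\Lambda_j\tau$. Stop when $\Lambda_j\ge\gamma^{-6}$ or when the last loud time is reached.

In each application $\zeta\le20\gamma^7$, and its error is multiplied by at most $\gamma^{-6}$. At the stopping time $t$, therefore,

$$D_1(\mu)\le\Gamma_jD_t(\mu_j)+80n\gamma,\qquad\Gamma_j\|\mu_j\|\le\Lambda_j^{-1/6}+80n\gamma.$$

If $\Lambda_j\ge\gamma^{-6}$, these give $D_1(\mu)\le161n\gamma$. If not, $t$ is the last loud time, so $\Gamma_jD_t(\mu_j)\le\Lambda_j^2\ell\tau\le\gamma$ and the same bound holds. Thus $\|\mu\langle Y\rangle\|\le162n\gamma$.

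For general $\mu$, note that $|\mu(1)|\le\tau$. Apply the zero-mass case to $(\mu-\mu(1)\pi_1)/2$. This gives $\|\mu\langle Y\rangle\|\le324n\gamma+\tau\le\varepsilon$. ∎

## 3. Compression

**Lemma 6.** Let $X$ have three states, and let $T$ be an observed variable with at most $N$ values. Let $\mathcal W$ be a list of observed tuples. Suppose each $W\in\mathcal W$ is independent of $T$ given $X$, and is the output of a three-state HMM whose first hidden state is $X$. Given $\delta\in(0,1)$, one can compute:

**(a)** a statistic $S=\psi(T)$ with $O(\delta^{-3})$ values and a Markov kernel $K$ from $S$ to $T$ such that, for every $W\in\mathcal W$,

$$\|\operatorname{Law}(W,T)-\operatorname{Law}(W,S)K\|\le\delta;$$

**(b)** a subspace $\mathcal E\subseteq\mathbb R^N$ of dimension at most three such that, for every $W\in\mathcal W$,

$$\sum_w\operatorname{dist}\big(\Pr(W=w,T=\cdot\,),\mathcal E\big)\le\delta.$$

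The time is polynomial in $N$, $|\mathcal W|$, $1/\delta$, and the lengths and alphabet sizes of the HMMs.

It matters below that the number of values of $S$ depends on $\delta$ alone.

*Proof.* Put $\delta_0=\delta/20$ and $p=\delta_0/N$. Compute estimates $\hat p_t$ of $\Pr(T=t)$ to within $p$, and keep the values with $\hat p_t\ge2p$. Each kept value has probability at least $p$. The other values have total probability at most $3\delta_0$.

Apply Proposition 3 to each $W$, with accuracy $p\delta_0/4$. Let $F$ be the union of the resulting sets of functions, and let $\tau$ be the smallest threshold. For each kept $t$, estimate

$$v_t=(E[f\mid T=t])_{f\in F}$$

to within $\tau/8$ in every coordinate.

The vector $v_t$ is a linear function of $\pi^t=\operatorname{Law}(X\mid T=t)$. Hence the $v_t$ span at most three dimensions. Choose among them a basis of maximal volume. By Cramer's rule, there are kept values $t_1,t_2,t_3$ such that every $v_t$ is a combination of $v_{t_1},v_{t_2},v_{t_3}$ with coefficients in $[-1,1]$.

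By enumerating triples and solving linear programs, we can therefore find $t_i$ and $c_{ti}\in[-1,1]$ for which the estimated vectors satisfy these relations to within $\tau/2$ in every coordinate. The true vectors then satisfy them to within $\tau$.

The measure $\mu=(p/4)(\pi^t-\sum_ic_{ti}\pi^{t_i})$ satisfies $|\mu|\le\operatorname{Law}(X)$. Writing $\lambda_t=\operatorname{Law}(W\mid T=t)$, Proposition 3 gives

$$\Big\|\lambda_t-\sum_ic_{ti}\lambda_{t_i}\Big\|\le\delta_0.\tag{7}$$

For (b), take the span of the three vectors $(\hat p_tc_{ti})_t$, with zeros at discarded values. The errors from (7), from discarding, and from estimating probabilities total at most $7\delta_0$.

For (a), partition $[-1,1]^3$ into cubes of side at most $\delta_0$. Let $\psi(t)$ be the cube containing $(c_{ti})_i$, with one extra value for all discarded $t$. Within a cube, the laws $\lambda_t$ differ by at most $5\delta_0$. So the kernel $\operatorname{Law}(T\mid S)$ has error at most $5\delta_0+6\delta_0$. Let $K$ be an empirical estimate of this kernel with average error at most $\delta_0$. ∎

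## 4. Proof of Theorem 1

### An improper learner

Let $S_{n+1}$ be constant. For $t=n,\dots,2$, apply Lemma 6 with $X=X_t$, $T=(Y_t,S_{t+1})$ and $W=Y_{<t}$. This is allowed because a time-reversed HMM is an HMM. We obtain $S_t$ and $K_t$. Let $S_1$ be constant, and let $K_1$ estimate the law of $(Y_1,S_2)$ to within $\delta$.

Applying $K_1,\dots,K_n$ in turn generates a string. Call its law $\widehat Q$. Kernels contract the norm, so

$$\|\widehat Q-\operatorname{Law}(Y)\|\le n\delta.\tag{8}$$

We can sample from $\widehat Q$ and compute its marginal probabilities in polynomial time. It remains to reduce the number of states to three.

### Cutting weak links

Put $\theta=\varepsilon/(6n)$ and

$$\Delta(r,t)=\|\operatorname{Law}(Y_{\ge r})-\operatorname{Law}(Y_{[r,t)})\otimes\operatorname{Law}(Y_{\ge t})\|.$$

We can estimate $\Delta(r,t)$ to within $\theta$. Replace the law of $Y$ by a version of $\widehat Q$ of accuracy $\theta/10$, and use Monte Carlo with the identity $\|P-Q\|=2E_P(1-Q/P)_+$.

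Starting at $r=1$, cut just before the first $t>r$ whose estimate is at most $2\theta$. Restart from $t$ and continue. The law of $Y$ is within $3n\theta$ of the product of its block marginals.

Independent three-state HMMs concatenate to a three-state HMM. So it suffices to treat one block, which we reindex as $1,\dots,n$. For a string $z$ of length $t-1$, put $\mu_z=\Pr(Y_{<t}=z,X_t=\cdot\,)$. Inside the block $\Delta\ge\theta$, so data processing gives

$$\sum_z\|\mu_z-\Pr(z)\pi_t\|\ge\theta\qquad(2\le t\le n).\tag{9}$$

### A local certificate

Run the improper learner on the block. Let $\mathcal E_t$ be the subspace of Lemma 6(b), pushed forward to the values of $S_t$.

A *label* at time $t$ consists of a three-row matrix $q_t$ and a column vector $c_t\in[-6n,6n]^3$. The rows of $q_t$ lie in $\mathcal E_t$ and have norm at most 3. At times $1$ and $n+1$, fix $q_t=(1,1,1)^{\mathsf T}$ and $c_t=0$.

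For a candidate three-state HMM, put $M_{t,y}=\operatorname{diag}(O_{t,y})P_t$, where the stochastic matrix $P_n$ is arbitrary. Define

$$d_t(\mu)=\|\mu q_tK_t-(\mu M_{t,y}q_{t+1})_y\|.$$

Both terms are signed measures on the values of $(Y_t,S_{t+1})$. Say that the candidate *passes* if

$$d_t(\mu)+\sum_y|\mu M_{t,y}c_{t+1}|\le|\mu c_t|+\eta\|\mu\|\tag{10}$$

holds for all $\mu$ when $t\ge2$, and for the candidate's initial law when $t=1$.

*Every passing candidate is accurate.* Let $Q_t$ be its matrix of laws of $Y_{\ge t}$ given $X_t$. Let $B_t$ decode $S_t$ into $Y_{\ge t}$ using $K_t,\dots,K_n$. Since $\sum_y\|\mu M_{t,y}\|\le\|\mu\|$, backward induction using (10) gives

$$\|\mu Q_t-\mu q_tB_t\|\le|\mu c_t|+(n+1-t)\eta\|\mu\|.$$

At $t=1$, applied to the initial law, this says that the candidate is within $n\eta$ of $\widehat Q$.

*The true model passes.* By Auerbach's lemma, there is a projection onto $\mathcal E_t$ of norm at most 3. Define the rows of $q_t$ by projecting the three laws $\operatorname{Law}(S_t\mid X_t=x)$. Lemma 6(b) gives

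$$\sum_z\|\mu_zq_t-\Pr(Y_{<t}=z,S_t=\cdot\,)\|\le4\delta.$$

Together with Lemma 6(a) and $\mu_zM_{t,y}=\mu_{zy}$, this yields $\sum_zd_t(\mu_z)\le9\delta$.

Define seminorms by $N_{n+1}=0$ and

$$N_t(\mu)=d_t(\mu)+\sum_yN_{t+1}(\mu M_{t,y}).$$

Then $N_t(\mu)\le6n\|\mu\|$ and $\sum_zN_t(\mu_z)\le\kappa:=9n\delta$. In particular $N_t(\pi_t)\le\kappa$.

Let $t\ge2$. By (9), there is a zero-mass unit vector $\nu$ with $N_t(\nu)\le2\kappa/\theta$. If $\mu=a\pi_t+b\nu$, then $|a|\le\|\mu\|$ and $|b|\le2\|\mu\|$. So $N_t(\mu)\le5\kappa\|\mu\|/\theta$ on the plane spanned by $\pi_t$ and $\nu$.

Choose a vector $c$ annihilating this plane, with $\max_i|c_i|=c_x=1$ for some state $x$. Set $c_t=N_t(e_x)c$. For any $\mu$, the vector $\mu-(\mu c)e_x$ lies in the plane and has norm at most $2\|\mu\|$. Hence

$$\big|N_t(\mu)-|\mu c_t|\big|\le10\kappa\|\mu\|/\theta.$$

This proves (10) with $\eta=20\kappa/\theta$.

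### Finding a passing candidate

Round the labels, the transition matrices and the initial law to $\delta$-nets. Each has bounded dimension, so the nets have polynomial size. Rounding changes (10) by $O(n\delta)\|\mu\|$. Thus some rounded candidate passes with $\eta=Cn\delta/\theta$, for an absolute constant $C$.

Fix the labels at $t$ and $t+1$, the matrix $P_t$, and the initial law if $t=1$. The left side of (10) is sublinear in $\mu$. The right side is linear on each cone cut out by the coordinate planes and the equation $\mu c_t=0$. It therefore suffices to check (10) on $O(1)$ extreme rays. The existence of a suitable emission matrix is then a linear program.

Dynamic programming over the labels now finds a passing candidate in polynomial time. Summed over the blocks, the error is at most $3n\theta+n\delta+n\eta$. This is at most $\varepsilon$ when $\delta$ is a small constant multiple of $\varepsilon^2/n^3$. ∎

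## 5. Proof of Theorem 2

We decompose the tree into paths and apply Lemma 6 along them. The recursion has logarithmic depth, so we must lose only a constant factor at each level.

### The algorithm

A *clade* $A$ is the set of leaves below a node. Let $Y_A$ be its observations and $X_A$ the state at that node. If $A$ is a single leaf, let $X_A$ be the state of its parent. A clade *hangs from* a path if its root is off the path and the parent of its root is on it.

A *view at $v$* is a tuple of statistics, one for each of several disjoint clades that hang from a single path starting at $v$. The empty tuple is allowed. By the Markov property, a view is the output of a three-state HMM with first hidden state $X_v$. For a list of views $\mathcal W$, let $\mathcal W*S$ be the list obtained by appending $S$ to each view.

A *summary* of $A$ is a statistic $S$ of $Y_A$ together with a decoding kernel $Q$ from $S$ to $Y_A$.

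If $|A|\ge2$, descend from its root, always choosing a larger child. This partitions $A$ into clades $L_1,\dots,L_m$, listed from top to bottom, with the final leaf as $L_m$. Each satisfies $|L_j|\le|A|/2$. Let $v_j$ be the parent of the root of $L_j$, so that $v_{m-1}=v_m$.

We use three procedures.

**Extend$(\mathcal W,L)$.** Compute $S=\mathrm{Summarize}(L,\mathcal W)$. Return $(\mathcal W*S)\cup\mathrm{Views}(L)$.

**Views$(A)$.** For a leaf, return the single view $(Y_A)$. Otherwise, start with the list containing the empty view, extend it by $L_m,\dots,L_1$ in turn, and return the result.

**Summarize$(A,\mathcal W)$.** Here $\mathcal W$ uses only leaves outside $A$. For a leaf, return $Y_A$ with the identity decoder. Otherwise:

1. Put $\mathcal W_1=\mathcal W$ and $\mathcal W_{j+1}=\mathrm{Extend}(\mathcal W_j,L_j)$.
2. Let $S_{m+1}$ be constant. For $j=m,\dots,1$, compute $U_j=\mathrm{Summarize}(L_j,\mathcal W_j*S_{j+1})$. Then compress $(U_j,S_{j+1})$ to $S_j$ by Lemma 6, with $X=X_{v_j}$, list $\mathcal W_j$ and accuracy $\delta$.
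3. Return $S_1$, with the decoder obtained by composing the kernels.

Each appended statistic belongs to a clade hanging at the current end of a view's path. So all the tuples are views at the current node. Each list has at most $2n$ views. Each summary has at most $\max(\ell,O(\delta^{-3}))$ values and is computed by $O(n)$ table lookups.

Views and Summarize make at most three recursive calls per $L_j$. Since $1+3\sum_j|L_j|^3\le|A|^3$, there are at most $n^3$ calls in all. The running time is $\mathrm{poly}(n,\ell,1/\delta)$.

### Extending an instrument

An *instrument over $\mathcal W$* is a random vector $h=\sum_{W\in\mathcal W}h^W(W)$. Its *cost* is the least value of $\sum_W\max\|h^W\|$ over such representations. These vectors appear only in the analysis and may have exponentially many coordinates.

Write $|h|_X=E\|E[h\mid X]\|$. For a summary $(S,Q)$ of $A$, define the seminorm

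$$R(h)=\big\|E\big[h\otimes(\mathbf 1_{Y_A}-Q(\cdot\mid S))\big]\big\|.$$

If $h$ is independent of $Y_A$ given $X$, then $R(h)\le2|h|_X$.

**Lemma 7.** Consider a call $\mathrm{Extend}(\mathcal W,L)$. Let $X$ be the state at the parent of $L$, and let $R$ refer to the summary $(S,Q)$ computed in the call. Suppose that:

- $h$ is an instrument over $\mathcal W$ with $\|E[h\mid X]\|\le2$ almost surely;
- $f$ is an instrument over $\mathrm{Views}(L)$ of cost at most $\lambda$, where $\lambda\ge1$, and $|f-\mathbf 1_{Y_L}|_X\le e$.

For every $\gamma\in(0,1]$, there is an instrument $h'$ over the returned list with

$$\operatorname{cost}(h')\le(1+\gamma)\operatorname{cost}(h)+C\lambda/\gamma,$$

$$|h'-h\otimes\mathbf 1_{Y_L}|_X\le C\big(R(h)+R(1)+e/\gamma\big).$$

Here $C$ is an absolute constant.

*Proof.* By splitting a state into identical copies, we may assume that $X$ has exactly three states.

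*A three-point identity.* Suppose $b_1\le b_2\le b_3$. Call $a$ a *peak* if $a_2\ge\max(a_1,a_3)$. For a nonconstant peak $a$ and any function $u$, there are scalars $\alpha,\kappa$ with

$$(b-b_2)(u-\alpha)=\kappa(a-a_2),\qquad|\kappa|\le\frac{\operatorname{osc}b\,\operatorname{osc}u}{\operatorname{osc}a}.\tag{11}$$

Moreover, $\alpha$ is a convex combination of $u_1$ and $u_3$ whose weights do not depend on $u$.

To see this, take weights proportional to $(b_2-b_1)(a_2-a_3)$ and $(b_3-b_2)(a_2-a_1)$. If both vanish, take $\alpha=u_1$. The functions $(b-b_2)(u-\alpha)$ and $a-a_2$ vanish at state 2, and this choice makes them proportional on states 1 and 3. The bound on $\kappa$ follows from $\max|a-a_2|=\operatorname{osc}a$.

*Functions available from $L$ alone.* Let $O=E[\mathbf 1_{Y_L}\mid X]$ and $\widehat O=E[Q(\cdot\mid S)\mid X]$. Say that a vector function of $X$ has *size at most $k$* if it equals $GO+G'\widehat O$, for matrices whose $\ell_1$ operator norms sum to at most $k$.

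The instrument $Gf+G'Q(\cdot\mid S)$ then has cost at most $k\lambda$. Its conditional mean differs from the given function by at most $ke$ in expected norm. A constant vector has size at most its norm, since $\sum_yO_y=1$. Hence the centered residual

$$r=O-\widehat O-E[O-\widehat O]$$

has size at most 4.

*Decomposing the product.* Fix a coordinate $i$, and put $b=E[h_i\mid X]$ and $B_i=\max|b|$. We claim that

$$bO_y=b\,E[M_y(S)\mid X]+u_y+\xi_y,\tag{12}$$

where $\sum_y|M_y|\le1+\gamma$ pointwise, $u$ has size $O(B_i/\gamma)$, and $E\|\xi\|\le R(h_i)+2B_iR(1)$.

Order the states so that $b$ is nondecreasing. For each $y$ such that $r_y$ is not monotone in this order, one of $\pm r_y$ is a nonconstant peak. Let $a$ be the sum of these peaks. It is a peak of size at most 4. On peaks, the linear functional $2a_2-a_1-a_3$ lies between $\operatorname{osc}a$ and $2\operatorname{osc}a$. Therefore

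$$\sum_{y:\ r_y\text{ not monotone}}\operatorname{osc}r_y\le2\operatorname{osc}a.\tag{13}$$

*Case 1: $\operatorname{osc}a>\gamma/2$.* Apply (11) to each $O_y$, with this $a$. We get

$$bO_y=\alpha_yb+b_2(O_y-\alpha_y)+\kappa_y(a-a_2).$$

Here $\alpha_y\ge0$, $\sum_y\alpha_y=1$ and $\sum_y|\kappa_y|\le12B_i/\gamma$. This is (12) with $M_y=\alpha_y$ and $\xi=0$.

*Case 2: $\operatorname{osc}a\le\gamma/2$.* Write

$$bO_y=b\widehat O_y+br_y+b\,E[O_y-\widehat O_y].$$

The last term goes into $\xi$ and contributes at most $B_iR(1)$.

If $r_y$ is not monotone, apply (11) to $r_y$ with the peak $\pm r_y$. Since $r_y$ is centered, $\max|r_y|\le\operatorname{osc}r_y$. We obtain

$$br_y=\alpha_yb+\beta_yr_y+\kappa_y,$$

with $|\alpha_y|\le\operatorname{osc}r_y$, $|\beta_y|\le3B_i$ and $|\kappa_y|\le3B_i\operatorname{osc}r_y$.

If $r_y$ is monotone, put $\alpha_y=\kappa_y=0$. Since $r_y$ is centered, we can choose $\beta_y\in[b_1,b_3]$ so that $(b-\beta_y)r_y$ has constant sign. Then

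$$E|(b-\beta_y)r_y|=|E[br_y]|.$$

These remainders also go into $\xi$. They total at most $R(h_i)+B_iR(1)$.

By (13), equation (12) now holds with $M_y=Q(y\mid S)+\alpha_y$ and $u_y=\beta_yr_y+\kappa_y$.

*Conclusion.* For each $i$, let $h'_{iy}$ be $h_iM_y(S)$ plus the instrument that approximates $u_y$. The products have total cost at most $(1+\gamma)\operatorname{cost}(h)$. Their conditional means are the first terms in (12), because $h$ and $S$ are independent given $X$. Finally, $\sum_iB_i\le6$ and $\sum_iR(h_i)=R(h)$. Both bounds follow. ∎

### The induction

Choose an absolute integer $p\ge3$ with $(8C+3)2^{2-p}\le1$. Set

$$\eta=\frac{\sigma\varepsilon}{2n^p},\qquad\delta=\frac{\eta}{4n^{p+2}},\qquad c_A=\frac{n^{p+2}}{|A|^2}.$$

We prove two statements together, by induction on $|A|$.

**(V)** There is an instrument $f$ over $\mathrm{Views}(A)$ with cost at most $|A|^p$ and $|f-\mathbf 1_{Y_A}|_{X_A}\le\eta|A|^p$.

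**(S)** The output of $\mathrm{Summarize}(A,\mathcal W)$ satisfies $R(h)\le\eta|A|^p$ for every instrument $h$ over $\mathcal W$ with cost at most $c_A$ and $\|E[h\mid X_A]\|\le1$ almost surely.

Both are immediate for a leaf. Let $|A|\ge2$ and put $\gamma_j=|L_j|/|A|$. Then

$$\sum_j\gamma_j=1,\qquad\sum_j|L_j|^p/\gamma_j\le2^{2-p}|A|^p.\tag{14}$$

**One sweep.** Consider the successive Extend calls in either procedure. Number the clades in the order they are visited, and let $X_j$ be the state at the parent of the $j$th clade. Start from any instrument $h_1$ with cost at most $c_A$ and $\|E[h_1\mid X_1]\|\le1$. We construct instruments $h_j$ over the successive lists with

$$\operatorname{cost}(h_j)\le4c_A,\qquad\|E[h_j\mid X_j]\|\le2.\tag{15}$$

Suppose (15) holds at $j$. Since $c_{L_j}\ge4c_A$, statement (S) for $L_j$ applies to $h_j/2$ and to the constant 1. Statement (V) for $L_j$ supplies the instrument $f$ in Lemma 7. That lemma, with $\gamma=\gamma_j$, gives $h_{j+1}$ such that

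$$e_j:=|h_{j+1}-h_j\otimes\mathbf 1_{Y_{L_j}}|_{X_j}\le4C\eta|L_j|^p/\gamma_j.\tag{16}$$

By (14) and $\prod_j(1+\gamma_j)\le3$,

$$\operatorname{cost}(h_{j+1})\le3\operatorname{cost}(h_1)+|A|^p/2\le4c_A.\tag{17}$$

Let $g_{j+1}=h_1\otimes\mathbf 1_{Y_{L_1}}\otimes\cdots\otimes\mathbf 1_{Y_{L_j}}$. Its conditional mean given $X_j$ has norm at most 1. By conditional independence, tensoring with $\mathbf 1_{Y_{L_j}}$ preserves $|h_j-g_j|_{X_j}$, where $g_1=h_1$. By the Markov property, passing from $X_j$ to $X_{j+1}$ averages the conditional means. Hence

$$|h_{j+1}-g_{j+1}|_{X_j}\le\sum_{i\le j}e_i\le\eta|A|^p\le\sigma.\tag{18}$$

Every possible state has probability at least $\sigma$, so $\|E[h_{j+1}\mid X_j]\|\le2$. The same bound holds given $X_{j+1}$. This proves (15) at $j+1$.

**Proof of (V).** Run the upward sweep with $h_1=1$, and take $f=h_{m+1}$. The two bounds are (17) and (18).

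**Proof of (S).** Run the downward sweep with $h_1=h$. Let $R_j$ refer to the summary $S_j$ of $L_j\cup\dots\cup L_m$, with $R_{m+1}=0$. Let $R_j'$ refer to $U_j$.

Make three successive replacements:

1. Replace the observations in $L_{j+1},\dots,L_m$ by the decoding of $S_{j+1}$.
2. Replace $Y_{L_j}$ by the decoding of $U_j$.
3. Replace $(U_j,S_{j+1})$ by the decoding of $S_j$.

The triangle inequality and Lemma 6(a) give

$$R_j(h_j)\le R_{j+1}(h_j\otimes\mathbf 1_{Y_{L_j}})+R'_j(h_j\otimes\mathbf 1_{S_{j+1}})+\delta\operatorname{cost}(h_j).$$

The first term is at most $R_{j+1}(h_{j+1})+2e_j$.

For the second term, $h_j\otimes\mathbf 1_{S_{j+1}}$ is an instrument over $\mathcal W_j*S_{j+1}$ that satisfies the bounds (15). By (S) for $L_j$, this term is at most $2\eta|L_j|^p$.

The third term is at most $\eta$. Summing over $j$ and using (14) and (16),

$$R_1(h)\le(8C+3)2^{2-p}\eta|A|^p\le\eta|A|^p.$$

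This completes the induction.

Finally, run Summarize on the set of all leaves, with only the empty view. Statement (S) with $h=1$ gives

$$\|\operatorname{Law}(Y)-\operatorname{Law}(S)Q\|\le\varepsilon/2.$$

Estimate the law of $S$ to within $\varepsilon/2$ and compose it with $Q$. The decoder is a composition of polynomial-size kernels along the tree. The result is therefore a latent tree model with polynomially many states, within $\varepsilon$ of the law of $Y$. ∎

## References

1. M. Cryan, L. A. Goldberg, P. W. Goldberg. Evolutionary trees can be learned in polynomial time in the two-state general Markov model. *SIAM J. Comput.* 31 (2001), 375–397.
2. D. Choo, Y. Dagan, C. Daskalakis, A. V. Kandiros. Learning and testing latent-tree Ising models efficiently. arXiv:2211.13291.
3. E. Mossel, S. Roch. Learning nonsingular phylogenies and hidden Markov models. *Ann. Appl. Probab.* 16 (2006), 583–614.
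4. M. Kearns, Y. Mansour, D. Ron, R. Rubinfeld, R. Schapire, L. Sellie. On the learnability of discrete distributions. STOC 1994.
5. D. Hsu, S. Kakade, T. Zhang. A spectral algorithm for learning hidden Markov models. *J. Comput. Syst. Sci.* 78 (2012).
6. A. Anandkumar, K. Chaudhuri, D. Hsu, S. Kakade, L. Song, T. Zhang. Spectral methods for learning multivariate latent tree structure. arXiv:1107.1283.
7. V. Sharan, S. Kakade, P. Liang, G. Valiant. Learning overcomplete HMMs. arXiv:1711.02309.
8. A. Bhaskara, A. Chen, A. Perreault, A. Vijayaraghavan. Smoothed analysis in unsupervised learning via decoupling. arXiv:1811.12361.
9. S. Kakade, A. Krishnamurthy, G. Mahajan, C. Zhang. Learning hidden Markov models using conditional samples. arXiv:2302.14753.
10. A. Liu, A. Moitra. Model stealing for any low-rank language model. arXiv:2411.07536.
11. J. Chang, B. Guo, Q. Yao. High dimensional stochastic regression with latent factors, endogeneity and nonlinearity. arXiv:1310.1990.
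12. C. Lam, Q. Yao, N. Bathia. Estimation of latent factors for high-dimensional time series. *Biometrika* 98 (2011).
13. B. Awerbuch, R. Kleinberg. Adaptive routing with end-to-end feedback: distributed learning and geometric approaches. STOC 2004.
14. D. Ron, Y. Singer, N. Tishby. On the learnability and usage of acyclic probabilistic finite automata. *J. Comput. Syst. Sci.* 56 (1998).
15. D. Sleator, R. Tarjan. A data structure for dynamic trees. *J. Comput. Syst. Sci.* 26 (1983).
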